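\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=3.0cm]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{rmk}{Remark}
\newenvironment{remark}{\begin{rmk}\rm}{\end{rmk}}

\title[Rigid jets and algebraic approximation]{Rigid jets and algebraic approximation of integrable forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a germ of holomorphic codimension one foliation in $({\mathbb C}^n,0)$, $n\geq 3$, cannot in general be approximated to finite order by algebraic foliations. We give an explicit $4$-jet that belongs to a convergent integrable $1$-form, but to no integrable $1$-form with polynomial or Nash coefficients. The same holds for Poisson structures in dimension three. The reason is a Kupka phenomenon that occurs only in the algebraic category, and in every multiplicity: an algebraic foliation whose restriction to a plane has a ``rigid jet'' is a cylinder over that plane. Very general jets are rigid, so their nontrivial unfoldings in the sense of Mattei are all transcendental. The proof goes by reduction modulo $p$ and a control of the two first terms of the $p$-divisor.
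\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
This paper is about the approximation of germs of holomorphic codimension one foliations by algebraic ones.

Such a germ is given by a convergent $1$-form $\omega$ in $({\mathbb C}^n,0)$ that is {\em integrable}, that is $\omega\wedge d\omega=0$. We say that $\omega$ is {\em algebraic} if its coefficients are algebraic over the field of rational functions. This includes polynomial forms, and the local generators of any foliation on a smooth algebraic variety, written in \'etale coordinates. The {\em $N$-jet} of $\omega$ is obtained by truncating its coefficients at degree $N$. By Artin's theorem \cite{Art}, the power series solutions of a system of polynomial equations can be approximated to any order by algebraic solutions. The theorem does not apply to the integrability condition, which is a differential equation. Thus we may ask whether any convergent integrable form $\omega$ has the following property:
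\begin{quote}
\em $(\star)$ For each $N$ there is an algebraic integrable $1$-form with the same $N$-jet as $\omega$.
\end{quote}

Property $(\star)$ holds in dimension two, where integrability is automatic. It holds when the singular locus has codimension at least three, since then $\omega=U\,df$ by Malgrange's theorem \cite{Mal}. It also holds when $d\omega(0)\ne0$, since then $\omega$ comes from a plane by Kupka's theorem \cite{Kup}, and for logarithmic forms. In each case it is enough to truncate the functions that appear in the description of $\omega$.

There are plane germs that are not conjugate to any algebraic germ, as shown by Genzmer and Teyssier \cite{Gen-T}, and Ram\'{\i}rez \cite{Ram} has given an explicit one. These examples depend on the whole Taylor series, and they satisfy $(\star)$. The approximation of foliations by Nash foliations, uniformly on compact sets, was raised by Demailly and Gaussier \cite{Dem-G} in connection with a conjecture of Bogomolov. Property $(\star)$ is the counterpart of their problem for germs and finite jets. We do not know of a printed source that states it in exactly this form, nor of an earlier germ for which it fails. We make no claim here about uniform approximation.

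Let us explain how to find a finite order obstruction. We write the coordinates as $(x,y,t_1,\ldots,t_m)$, with $m=n-2$, and we put
\begin{equation}
\label{eq:omega}
\omega=a\,dx+b\,dy+\sum_{j=1}^m c_j\,dt_j .
\end{equation}
We regard $\omega$ as an {\em unfolding} of its restriction $\omega_0=a_0\,dx+b_0\,dy$ to the plane $\Pi=(t_1=\cdots=t_m=0)$. We say that $\omega$ is a {\em cylinder over $\Pi$} if $\omega=U\,\Phi^*\omega_0$, where $U$ is a unit and $\Phi$ is a holomorphic retraction onto $\Pi$. Mattei \cite{Mat} has shown that plane singularities of multiplicity at least three have unfoldings that are not cylinders. We shall see that two homogeneous terms of $\omega_0$ are enough to prevent any such unfolding from being algebraic.

Our strategy is to reduce modulo a prime $p$. In characteristic $p$, the $p$-curvature of a foliation vanishes on a subfoliation of corank one. This subfoliation is transversal to $\Pi$ unless the {\em $p$-divisor} of $\omega_0$ has a component of multiplicity at least $p$. The idea of using the kernel of the $p$-curvature comes from Cerveau, Lins Neto, Loray, Pereira and Touzet \cite{CLLPT} and from Loray, Pereira and Touzet \cite{LPT}. The closest earlier work is that of Mendson and Pereira \cite{Men-P}, who use this kernel and its degeneracy divisor to study deformations of foliations of projective spaces.

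In our local problem only a finite jet of $\omega_0$ is known, while the $p$-divisor has multiplicity of order $p$ at the origin. Moreover, in our examples its tangent cone does have components of multiplicity $p$. The main point is to show that the next homogeneous term destroys all of them, whatever the remaining terms of $\omega_0$ may be. We do it by a computation on the family of Bernoulli equations
\begin{equation}
\label{eq:beta}
\beta_{\nu,\lambda}=(1-\nu\lambda)F_0\,dx+\lambda x\,dF_0+x^\nu(x\,dy-y\,dx),\qquad F_0=y^\nu-x^{\nu-1}y .
\end{equation}

The main results of this paper are:

\begin{theorem}
\label{teo:main}
Take $n\geq3$ and $\lambda\in{\mathbb C}\setminus{\mathbb Q}$. Put $t=t_1$ and $F=y^3-x^2y+tx^3$. The form
$$
J=(1-3\lambda)F\,dx+\lambda x\,dF+x^3(x\,dy-y\,dx)
$$
is the $4$-jet of a convergent integrable $1$-form in $({\mathbb C}^n,0)$ whose Taylor coefficients are in ${\mathbb Q}(\lambda)$. It is not the $4$-jet of any algebraic integrable $1$-form.
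\end{theorem}

\begin{theorem}
\label{teo:rigidity}
Take $\nu\geq 2$ and an algebraic integrable $1$-form $\omega$ in $({\mathbb C}^n,0)$. Assume that the $(\nu+1)$-jet of $\omega_0$ is one of the following:
\begin{enumerate}
\item[a)] The form $\beta_{\nu,\lambda}$, with $\lambda\in{\mathbb C}\setminus{\mathbb Q}$.
\item[b)] A sum $\omega_\nu+\omega_{\nu+1}$ of homogeneous forms of degrees $\nu$ and $\nu+1$, whose $4\nu+6$ coefficients are algebraically independent over $\mathbb Q$.
\end{enumerate}
Then $\omega$ is a cylinder over $\Pi$.
\end{theorem}

Theorem \ref{teo:rigidity} assumes neither equisingularity nor any condition on the higher order terms. It implies that a convergent integrable form with such a plane jet satisfies $(\star)$ if and only if it is a cylinder.

We prove Theorem \ref{teo:rigidity} in Section \ref{sec:rigid}. In the last section we construct a convergent unfolding of $\beta_{3,\lambda}$ that is not a cylinder, and we obtain Theorem \ref{teo:main}.

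\section{Algebraic forms and cylinders}
Here we recall two standard facts. We denote by $\mathfrak m$ the maximal ideal of the power series ring under consideration.

The first one is Eisenstein's theorem. It is the only arithmetic property of algebraic series that we use.

\begin{lemma}
\label{lema:eisenstein}
The Taylor coefficients of an algebraic power series lie in a finitely generated subring of $\mathbb C$.
\end{lemma}
\begin{proof}
The algebraic series in the variables $X=(X_1,\ldots,X_n)$ form the henselization of the local ring of the affine space at the origin. Hence such a series is a polynomial in $X$ and $W(X)$, where $W(X)$ is the solution with $W(0)=0$ of a square polynomial system $G(X,W)=0$ such that
$$
G(0,0)=0,\qquad \Delta=\det\frac{\partial G}{\partial W}(0,0)\ne0 .
$$
Solving the system degree by degree, we see that the coefficients of $W(X)$ are in the ring generated by $1/\Delta$ and the coefficients of $G$.
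\end{proof}

In particular, algebraic series are convergent, by the implicit function theorem. The second fact is the usual criterion for an unfolding to be trivial.

\begin{lemma}
\label{lema:cylinder}
Let $\omega$ be a convergent integrable form as in Equation (\ref{eq:omega}), with $a_0,b_0$ coprime. If all the $c_j$ belong to the ideal $(a,b)$ of ${\mathbb C}[[x,y,t_1,\ldots,t_m]]$, then $\omega$ is a cylinder over $\Pi$.
\end{lemma}
\begin{proof}
We do induction on $m$. By faithful flatness, $c_m$ is in the ideal generated by $a,b$ in the ring of convergent series. Thus there is a holomorphic vector field
$$
\xi=\partial_{t_m}+f\partial_x+g\partial_y
$$
with $\omega(\xi)=0$. Integrability gives $\omega\wedge L_\xi\omega=0$. Since the coefficients of $\omega$ have no common factor, we have $L_\xi\omega=h\omega$ with $h$ holomorphic. Projecting along the flow of $\xi$, we find that $\omega$ is a unit times the pull-back of its restriction to $t_m=0$. This restriction satisfies the same hypotheses.
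\end{proof}

\begin{remark}
\label{rk:cylinder}
Any cylinder $U\,\Phi^*\omega_0$ satisfies $(\star)$. Indeed, replacing $U$, $\Phi$ and $\omega_0$ by truncations of high order, we get polynomial forms that are still integrable.
\end{remark}

\section{Unfoldings in positive characteristic}
\label{sec:charp}
Let $k$ be an algebraically closed field of characteristic $p>0$. We put ${\mathcal O}=k[[x,y,t_1,\ldots,t_m]]$ and we denote by $K$ its field of fractions. The $k$-derivations of $K$ are the $K$-linear combinations of the partial derivatives, and the $p$-th power of a derivation is again a derivation. Recall also that $d\rho=0$ if and only if $\rho\in K^p$.

Consider a nonzero integrable form $\omega$ with coefficients in $\mathcal O$. The space $\mathcal T$ of derivations $w$ such that $\omega(w)=0$ is closed under Lie brackets. The {\em $p$-curvature} is the map
$$
\Psi:{\mathcal T}\rightarrow K,\qquad \Psi(w)=\omega(w^p).
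$$
By Jacobson's formula, $(w+w')^p-w^p-w'^p$ is a Lie polynomial in $w,w'$. By Hochschild's formula, $(hw)^p-h^pw^p$ is a multiple of $w$. Hence
\begin{equation}
\label{eq:plinear}
\Psi(w+hw')=\Psi(w)+h^p\Psi(w'),\qquad w,w'\in{\mathcal T},\ h\in K.
\end{equation}
The next lemma is known, see \cite{CLLPT,LPT,Men-P}. We give the short proof.

\begin{lemma}
\label{lema:ratio}
If $v,w\in{\mathcal T}$ and $\Psi(v)\ne0$, then $\Psi(w)/\Psi(v)\in K^p$.
\end{lemma}
\begin{proof}
Put $\eta=\omega/\Psi(v)$, so that $\eta(v^p)=1$. For any $w'\in{\mathcal T}$ we have $[v^p,w']=(\mathrm{ad}\,v)^p(w')\in{\mathcal T}$. Thus $d\eta(v^p,w')=0$. Since $d\eta$ also vanishes on ${\mathcal T}\times{\mathcal T}$, the form $\eta$ is closed.

We may assume that $\rho=\Psi(w)/\Psi(v)\neq0$. Then $\eta/\rho=\omega/\Psi(w)$ is closed as well, and hence $d\rho=\kappa\eta$ for some $\kappa\in K$. This gives $v(\rho)=0$, and therefore $\kappa=v^p(\rho)=0$.
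\end{proof}

\begin{definition}
Let $\omega_0=a_0\,dx+b_0\,dy$ be a form with coefficients in $k[[x,y]]$. Its {\em $p$-divisor} is given by the series
$$
\psi(\omega_0)=\omega_0(v_0^p),\qquad v_0=b_0\partial_x-a_0\partial_y .
$$
We say that $\omega_0$ is {\em $p$-free} if $\psi(\omega_0)$ is not divisible by the $p$-th power of any non unit. In particular $\psi(\omega_0)\ne0$.
\end{definition}

\begin{proposition}
\label{pro:trivial}
Let $\omega$ be an integrable form as in Equation (\ref{eq:omega}), with coefficients in $\mathcal O$. Assume that $a_0,b_0$ are coprime non units and that $\omega_0$ is $p$-free. Then $c_j\in(a,b)$ for $j=1,\ldots,m$.
\end{proposition}
\begin{proof}
Put $v=b\partial_x-a\partial_y\in{\mathcal T}$. This derivation is linear over $k[[t_1,\ldots,t_m]]$, so the restriction of $\Psi(v)\in{\mathcal O}$ to $\Pi$ is $\psi(\omega_0)$. In particular $\Psi(v)\neq0$. The restriction to $\Pi$ of a non unit is a non unit. Hence, for any irreducible $g\in{\mathcal O}$ we have:
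\begin{enumerate}
\item The element $g$ does not divide both $a$ and $b$.
\item The order of $\Psi(v)$ along $g$ is smaller than $p$.
\end{enumerate}

Fix $j$ and let ${\mathcal T}_j$ be the set of elements of $\mathcal T$ of the form $\partial_{t_j}+f_1\partial_x+f_2\partial_y$, with $f_1,f_2\in K$. It is an affine line over $K$ with direction $v$. By Equation (\ref{eq:plinear}) and Lemma \ref{lema:ratio}, there is exactly one $\xi\in{\mathcal T}_j$ such that $\Psi(\xi)=0$. More precisely, for any $w\in{\mathcal T}_j$ we have
$$
\xi=w-hv,\qquad h^p=\Psi(w)/\Psi(v).
$$

Let us see that $\xi$ has no pole along an irreducible $g$. In view of (1), one of the derivations
$$
\partial_{t_j}-(c_j/a)\partial_x,\qquad \partial_{t_j}-(c_j/b)\partial_y
$$
has its coefficients in the local ring ${\mathcal O}_{(g)}$, and we take it as $w$. It preserves ${\mathcal O}_{(g)}$, so $\Psi(w)\in{\mathcal O}_{(g)}$. By (2) we get $p\cdot\mathrm{ord}_g h>-p$, that is $h\in{\mathcal O}_{(g)}$.

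Since $\mathcal O$ is factorial, the coefficients of $\xi$ are in $\mathcal O$. Now $\omega(\xi)=0$ means that $c_j\in(a,b)$.
\end{proof}

\section{Initial terms of the $p$-divisor}
We show here that being $p$-free can be guaranteed by a jet whose order does not depend on $p$.

Fix $\nu\geq2$. Let ${\mathcal J}_\nu$ be the affine space over $\mathbb Z$ of the sums $\omega_\nu+\omega_{\nu+1}$, where $\omega_i=a_i\,dx+b_i\,dy$ has homogeneous coefficients of degree $i$ in $x,y$. Consider a form
$$
\omega_0=\omega_\nu+\omega_{\nu+1}+\cdots
$$
over $k$. The derivation $b_i\partial_x-a_i\partial_y$ raises degrees by $i-1$. Thus the decomposition of $\psi(\omega_0)$ into homogeneous parts is
$$
\psi(\omega_0)=\psi_d+\psi_{d+1}+\cdots,\qquad d=p(\nu-1)+\nu+1,
$$
where the coefficients of $\psi_d$ and $\psi_{d+1}$ are polynomial functions on ${\mathcal J}_\nu$.

\begin{definition}
We denote by ${\mathcal U}_p$ the set of jets in ${\mathcal J}_\nu(\overline{\mathbb F}_p)$ such that $a_\nu,b_\nu$ are coprime and there is no nonzero linear form $\ell$ whose power $\ell^p$ divides both $\psi_d$ and $\psi_{d+1}$.
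\end{definition}

The set ${\mathcal U}_p$ is Zariski open. Indeed, the divisibility conditions define a closed subset of ${\mathbb P}^1\times{\mathcal J}_\nu$, and its projection on ${\mathcal J}_\nu$ is closed.

\begin{proposition}
\label{pro:initial}
Let $\omega_0$ be a form over $\overline{\mathbb F}_p$ whose $(\nu+1)$-jet is in ${\mathcal U}_p$. Then $a_0,b_0$ are coprime and $\omega_0$ is $p$-free.
\end{proposition}
\begin{proof}
The initial forms of $a_0,b_0$ are coprime, hence so are $a_0,b_0$. The forms $\psi_d,\psi_{d+1}$ are not both zero, so $\psi(\omega_0)\ne0$. Suppose that $\psi(\omega_0)=g^ph$, where $g$ has initial form $g_e$ of degree $e\geq1$. In characteristic $p$ we have
$$
g^p=g_e^p+(\mbox{terms of degree at least }pe+p),
$$
and $h$ has order at least $d-pe$. It follows that $g_e^p$ divides both $\psi_d$ and $\psi_{d+1}$. Any linear factor of $g_e$ gives a contradiction.
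\end{proof}

\section{The $p$-divisor of a Bernoulli equation}
The following computation is the key point in the proof of Theorem \ref{teo:rigidity}.

\begin{proposition}
\label{pro:bernoulli}
Assume that $p$ does not divide $\nu(\nu-1)$ and take $\lambda\in\overline{\mathbb F}_p\setminus{\mathbb F}_p$. Then $\beta_{\nu,\lambda}\in{\mathcal U}_p$. In particular ${\mathcal U}_p$ is not empty.
\end{proposition}
\begin{proof}
We put $k=\overline{\mathbb F}_p$ and $\beta=\beta_{\nu,\lambda}$. Note that $p$ is odd and $1-\nu\lambda\neq0$. Let us write
$$
z=y/x,\qquad u=1/x,\qquad P(z)=z^\nu-z,
$$
so that $F_0=x^\nu P$ and $\partial_yF_0=x^{\nu-1}P'$. The polynomial $P'=\nu z^{\nu-1}-1$ has $\nu-1$ simple roots. At any of them we have
\begin{equation}
\label{eq:critical}
P(r)=\frac{1-\nu}{\nu}\,r\neq0 .
\end{equation}
Thus $xF_0\,\partial_yF_0$ is a product of distinct linear forms. By Euler's identity
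\begin{equation}
\label{eq:ab}
a_\nu=F_0-\lambda y\,\partial_yF_0,\qquad b_\nu=\lambda x\,\partial_yF_0 .
\end{equation}
These forms are coprime, since $a_\nu(0,y)=(1-\nu\lambda)y^\nu$ and $F_0$ is prime to $\partial_yF_0$.

{\em First step: the term $\psi_d$.} In the coordinates $z,u$ we have
$$
\beta=-x^{\nu+2}P\,\bigl(du-(Au+B)\,dz\bigr),\qquad A=\lambda P'/P,\quad B=1/P .
$$
Consider the derivation $\delta=\partial_z+(Au+B)\partial_u$. The derivation $v_0$ associated to $\beta$ is proportional to $\delta$, and $v_0(z)=-(xa_0+yb_0)/x^2=-x^{\nu-1}P$. Hence $v_0=-x^{\nu-1}P\,\delta$. We have
$$
\delta^p(z)=0,\qquad \delta^p(u)=A_pu+B_p,
$$
where $A_p,B_p\in k(z)$ have poles only at roots of $P$ or at infinity. By Hochschild's formula we get
\begin{equation}
\label{eq:psi}
\psi(\beta)=x^dP^{p+1}(A_p+xB_p).
\end{equation}
Jacobson's formula gives $A_p=(\partial_z+A)^p(1)=A^p+A^{(p-1)}$. The derivative of order $p-1$ of $1/(z-c)$ is $-1/(z-c)^p$, and hence $A_p=(\lambda^p-\lambda)(P'/P)^p$. We conclude that
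$$
\psi_d=(\lambda^p-\lambda)\,xF_0\,(\partial_yF_0)^p .
$$
Up to a constant, the only linear forms $\ell$ such that $\ell^p$ divides $\psi_d$ are the forms $y-rx$ with $P'(r)=0$. By Equation (\ref{eq:psi}) we have $\psi_{d+1}=x^{d+1}P^{p+1}B_p$. So it is enough to prove that $B_p(r)\neq0$ for each root $r$ of $P'$.

{\em Second step: the value $B_p(r)$.} The derivation $\partial_z$ acts on the ring ${\mathcal O}_r=k[z]/(z-r)^p$, where $P$ is invertible. Put
$$
q_r=\frac{P}{P(r)}-1,\qquad e_r=\sum_{i=0}^{p-1}\binom{\lambda}{i}q_r^{\,i} .
$$
Since $(z-r)^2$ divides $q_r$, we have $q_r^{\,p-1}=0$ in ${\mathcal O}_r$. Therefore $e_r$ is a unit of ${\mathcal O}_r$ such that $e_r'=Ae_r$ and $e_r(r)=1$. For $Q\in k[z]$, we define
$$
\Lambda_r(Q)=\mbox{the coefficient of $(z-r)^{p-1}$ in }\ \frac{Q}{Pe_r}\in{\mathcal O}_r .
$$
In the ring ${\mathcal O}_r[u]$ we have $\delta(u/e_r)=1/(Pe_r)$, and then
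$$
\delta^p(u/e_r)=\left(\frac{1}{Pe_r}\right)^{(p-1)}=(p-1)!\,\Lambda_r(1)=-\Lambda_r(1).
$$
The derivation $\delta^p$ vanishes on ${\mathcal O}_r$, so $\delta^p(u)=-e_r\Lambda_r(1)$. That is
$$
B_p(r)=-\Lambda_r(1).
$$

{\em Third step: nonvanishing.} Consider the operator $D(f)=Pf'-\lambda P'f$ on $k[z]$. We have
$$
\frac{D(f)}{Pe_r}=\left(\frac{f}{e_r}\right)'
$$
in ${\mathcal O}_r$, and a derivative has no term in $(z-r)^{p-1}$. Thus each $\Lambda_r$ vanishes on the image of $D$. Now, for any $i\geq0$ the polynomial $D(z^i)$ has degree $i+\nu-1$, because its leading coefficient $i-\nu\lambda$ is not zero. It follows that
$$
k[z]=D(k[z])+\langle 1,z,\ldots,z^{\nu-2}\rangle .
$$
By the Chinese remainder theorem, the $\nu-1$ linear forms $\Lambda_r$ are independent on $k[z]$. Hence the square matrix
$$
\bigl(\Lambda_r(z^i)\bigr),\qquad P'(r)=0,\quad 0\leq i\leq \nu-2,
$$
is invertible. In particular $\Lambda_r(1)\ne0$ for at least one root $r$.

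Finally, the roots of $P'$ are the points $\zeta r$ with $\zeta^{\nu-1}=1$. We have $P(\zeta z)=\zeta P(z)$ and $e_{\zeta r}(\zeta z)=e_r(z)$. This gives $\Lambda_{\zeta r}(1)=\zeta^{-p}\Lambda_r(1)\neq0$, and the proof is complete.
\end{proof}

\section{Rigid jets}
\label{sec:rigid}
We now return to characteristic zero.

\begin{definition}
A jet $\sigma\in{\mathcal J}_\nu({\mathbb C})$ is {\em rigid} if, for any finitely generated subring $R\subset{\mathbb C}$ containing its coefficients, there are a prime $p$ and a homomorphism $R\rightarrow\overline{\mathbb F}_p$ that sends $\sigma$ into ${\mathcal U}_p$.
\end{definition}

The forms $a_\nu,b_\nu$ of a rigid jet are coprime, since their resultant has a nonzero reduction.

\begin{proposition}
\label{pro:arerigid}
The jets in a) and b) of Theorem \ref{teo:rigidity} are rigid.
\end{proposition}
\begin{proof}
Let $R_0\subset R$ be the subring generated by the coefficients of the jet. In case a) we have $R_0={\mathbb Z}[\lambda]$. By Chevalley's theorem there is a nonzero $g\in R_0$ such that any homomorphism $R_0\rightarrow\overline{\mathbb F}_p$ that does not kill $g$ extends to $R$. We consider only primes $p$ that do not divide $\nu(\nu-1)$.

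{\em Case b).} The ring $R_0$ is the coordinate ring of ${\mathcal J}_\nu$. Take $p$ such that $g$ is nonzero modulo $p$. The open set $g\neq0$ meets ${\mathcal U}_p$, which is open and nonempty by Proposition \ref{pro:bernoulli}. Any point of the intersection gives the desired homomorphism.

{\em Case a).} In view of Proposition \ref{pro:bernoulli}, we only need a homomorphism ${\mathbb Z}[\lambda]\rightarrow\overline{\mathbb F}_p$ that does not kill $g$ and sends $\lambda$ outside ${\mathbb F}_p$. It clearly exists if $\lambda$ is transcendental. If $\lambda$ is algebraic, the field ${\mathbb Q}(\lambda)$ is not $\mathbb Q$. By Chebotarev's theorem it has infinitely many primes of residue degree greater than one. For all but finitely many of them, the residue field is generated by the image of $\lambda$ and the image of $g$ is not zero.
\end{proof}

\begin{proposition}
\label{pro:lifting}
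Let $\omega$ be a formal integrable form over $\mathbb C$, as in Equation (\ref{eq:omega}), whose Taylor coefficients lie in a finitely generated subring $R\subset{\mathbb C}$. If the $(\nu+1)$-jet of $\omega_0$ is rigid, then $c_j\in(a,b)$ for $j=1,\ldots,m$.
\end{proposition}
\begin{proof}
Suppose that $c_j\notin(a,b)$. By Krull's intersection theorem there is $N$ such that $c_j\notin(a,b)+{\mathfrak m}^{N}$. Hence there is a linear form $\Theta$ on ${\mathbb C}[[x,y,t_1,\ldots,t_m]]/{\mathfrak m}^N$ such that
\begin{equation}
\label{eq:theta}
\Theta(c_j)=1,\qquad \Theta(Ma)=\Theta(Mb)=0\quad\mbox{for any monomial }M .
\end{equation}
We enlarge $R$ so that it contains the finitely many values of $\Theta$ on monomials.

Take a homomorphism $R\rightarrow\overline{\mathbb F}_p$ that sends the jet of $\omega_0$ into ${\mathcal U}_p$, and apply it to $\omega$ and to $\Theta$. We obtain an integrable form $\bar\omega$ over $\overline{\mathbb F}_p$ for which the relations (\ref{eq:theta}) still hold. Thus $\bar c_j\notin(\bar a,\bar b)$. On the other hand, Propositions \ref{pro:initial} and \ref{pro:trivial} show that $\bar c_j\in(\bar a,\bar b)$, which is a contradiction.
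\end{proof}

Let $\omega$ be as in Theorem \ref{teo:rigidity}. By Lemma \ref{lema:eisenstein} and Proposition \ref{pro:arerigid}, it satisfies the hypotheses of Proposition \ref{pro:lifting}. Then it is a cylinder by Lemma \ref{lema:cylinder}. This proves Theorem \ref{teo:rigidity}.

\begin{corollary}
\label{cor:iff}
Let $\omega$ be a convergent integrable form such that the $(\nu+1)$-jet of $\omega_0$ is rigid. Then $\omega$ satisfies $(\star)$ if and only if it is a cylinder over $\Pi$.
\end{corollary}
\begin{proof}
Cylinders satisfy $(\star)$ by Remark \ref{rk:cylinder}. If $\omega$ is not a cylinder, Lemma \ref{lema:cylinder} and Krull's theorem give $j$ and $N\geq\nu+1$ such that
$$
c_j\notin(a,b)+{\mathfrak m}^{N+1}.
$$
This condition and the rigidity of the plane jet depend only on the $N$-jet of $\omega$. By Lemma \ref{lema:eisenstein} and Proposition \ref{pro:lifting}, no algebraic integrable form has that $N$-jet.
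\end{proof}

\begin{remark}
A holomorphic plane germ with a jet as in b) is desingularized by one blow-up. By Mattei's theorem \cite{Mat}, it has a universal equisingular unfolding with smooth base of dimension $(\nu-1)(\nu-2)/2$. For $\nu\geq3$ this unfolding is not trivial, so it does not satisfy $(\star)$, even when the plane germ is polynomial. Moreover, property $(\star)$ is invariant under formal changes of coordinates and multiplication by formal units, as we see by truncating them. Hence none of the nontrivial unfoldings of such a germ is formally equivalent to an algebraic foliation.
\end{remark}

\section{A convergent unfolding with no algebraic approximation}
Here we prove Theorem \ref{teo:main}, in any multiplicity $\nu\geq3$. We fix $\lambda\in{\mathbb C}\setminus{\mathbb Q}$ and we put $t=t_1$ and
$$
F=y^\nu-x^{\nu-1}y+tx^\nu,\qquad J_\nu=(1-\nu\lambda)F\,dx+\lambda x\,dF+x^\nu(x\,dy-y\,dx).
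$$
The restriction of $J_\nu$ to $\Pi$ is $\beta_{\nu,\lambda}$, and $J_3=J$. We first extend $J_\nu$ to an integrable form, by the classical Gauss--Manin construction.

\begin{proposition}
\label{pro:convergent}
There is a convergent integrable form in the variables $x,y,t$, with Taylor coefficients in ${\mathbb Q}(\lambda)$, whose $(\nu+1)$-jet is $J_\nu$.
\end{proposition}
\begin{proof}
Put $z=y/x$, $u=1/x$ and $P(z,t)=z^\nu-z+t$, so that $F=x^\nu P$. For small $t$, the polynomials $P$ and $\partial_zP$ are coprime in $z$. Thus any polynomial $Q(z)$ of degree at most $\nu-2$ may be written in a unique way as
$$
Q=C\,\partial_zP+S\,P,\qquad \deg_z C\leq\nu-1,\quad \deg_z S\leq\nu-2 .
$$
The polynomials $C$ and $S$ depend linearly on $Q$, through matrices with entries in ${\mathbb Q}(t)$ that are regular at $t=0$. Hence
$$
\partial_tQ=\partial_zC+(\lambda+1)S,\qquad Q(z,0)=1,
$$
is a nonsingular linear Cauchy problem in the space of polynomials of degree at most $\nu-2$. Let $Q(z,t)$ be its solution and let $C(z,t)$ be the corresponding polynomial. Their coefficients are convergent series in ${\mathbb Q}(\lambda)[[t]]$, and they satisfy
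$$
P\,(\partial_tQ-\partial_zC)=(\lambda+1)(Q-C\,\partial_zP).
$$
This equality says that the multivalued form $\theta=P^{-\lambda-1}(Q\,dz+C\,dt)$ is closed. Therefore
$$
\omega=-x^{\nu+2}P^{\lambda+1}\bigl(d(uP^{-\lambda})-\theta\bigr)
$$
is integrable. In the coordinates $x,y,t$ we have
$$
\omega=(1-\nu\lambda)F\,dx+\lambda x\,dF+x^\nu Q(y/x,t)(x\,dy-y\,dx)+x^{\nu+2}C(y/x,t)\,dt .
$$
In view of the degrees of $Q$ and $C$, this form is holomorphic at the origin. Since $Q(z,0)=1$, its $(\nu+1)$-jet is $J_\nu$.
\end{proof}

\begin{proposition}
\label{pro:nontrivial}
Let $\omega$ be a formal $1$-form as in Equation (\ref{eq:omega}) whose $(\nu+1)$-jet is $J_\nu$. Then $c_1\notin(a,b)$.
\end{proposition}
\begin{proof}
We have $c_1=\lambda x^{\nu+1}$ modulo ${\mathfrak m}^{\nu+2}$. Suppose that $c_1=fa+gb$ and restrict this equality to $\Pi$. The initial forms $a_\nu,b_\nu$ are those of Equation (\ref{eq:ab}). They are linearly independent, so $f(0)=g(0)=0$. Taking the terms of degree $\nu+1$, we find linear forms $\ell_1,\ell_2$ such that
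$$
x^{\nu+1}=\ell_1\,(F_0-\lambda y\,\partial_yF_0)+\ell_2\,\lambda x\,\partial_yF_0 .
$$
Putting $x=0$, we see that $\ell_1=\alpha x$ for a constant $\alpha$. Now we evaluate at $(x,y)=(1,r)$, where $\nu r^{\nu-1}=1$. Here $\partial_yF_0$ vanishes, and as in Equation (\ref{eq:critical}) we get
$$
1=\alpha\,\frac{1-\nu}{\nu}\,r .
$$
This must hold for $\nu-1\geq2$ distinct values of $r$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Take $\nu=3$. The form of Proposition \ref{pro:convergent}, considered in $({\mathbb C}^n,0)$, is convergent and integrable and has $4$-jet $J$.

Suppose that $\omega$ is an algebraic integrable form with $4$-jet $J$. The $4$-jet of $\omega_0$ is $\beta_{3,\lambda}$, which is rigid by Proposition \ref{pro:arerigid}. By Lemma \ref{lema:eisenstein} and Proposition \ref{pro:lifting} we have $c_1\in(a,b)$. This contradicts Proposition \ref{pro:nontrivial}.
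\end{proof}

\begin{remark}
The proof shows more: no formal integrable form with $4$-jet $J$ has its coefficients in a finitely generated ring. For instance, take $\lambda=\sqrt{-1}$ and a prime $p>3$ with $p\equiv3 \pmod 4$. The proof of Proposition \ref{pro:nontrivial} remains valid in characteristic $p$. Together with Propositions \ref{pro:trivial}, \ref{pro:initial} and \ref{pro:bernoulli}, it shows that $J$ has no formal integrable extension over $\overline{\mathbb F}_p$.
\end{remark}

In dimension three, the bivector obtained by contracting $\partial_x\wedge\partial_y\wedge\partial_t$ with a $1$-form $\omega$ satisfies the Jacobi identity if and only if $\omega$ is integrable. The bivector and the form have the same coefficients, up to sign. Thus Theorem \ref{teo:main} gives:

\begin{corollary}
There is a germ of holomorphic Poisson structure in $({\mathbb C}^3,0)$ whose $4$-jet is not the $4$-jet of any Poisson structure with polynomial or algebraic coefficients.
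\end{corollary}

\end{document}
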